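\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,indentfirst}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{Global Nonlinear Stability of Decelerating Friedmann Solutions of the Einstein--Euler Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For the Einstein--Euler equations with zero cosmological constant and pressure $p=K\rho$, we prove that the spatially flat Friedmann solution on $\R^3$ is nonlinearly stable to the future under localized perturbations without symmetry. This holds for general perturbations when $0<K<1/9$, and for irrotational ones when $0<K<1/3$.\\
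\emph{Keywords}: Einstein--Euler equations; Decelerated expansion; Global nonlinear stability.\\
\emph{2020 MSC}: 35Q76; 35L60; 83F05.
\end{abstract}

\section{Introduction and main results}

In general relativity, a self-gravitating perfect fluid is described by the Einstein--Euler equations, the basic model of cosmology. The unknowns are a metric $\wt g$ of signature $(-,+,+,+)$, a density $\rho>0$ and a future-directed unit timelike velocity $\wt u$. For zero cosmological constant and pressure $p=K\rho$, the equations are
\begin{equation}\label{EE}
\Ric(\wt g)-\tfrac12R(\wt g)\,\wt g=\mathbf T,\qquad \dv_{\wt g}\mathbf T=0,\qquad
\mathbf T_{\mu\nu}=(1+K)\rho\,\wt u_\mu\wt u_\nu+K\rho\,\wt g_{\mu\nu}.
\end{equation}
Throughout the paper $0<K<1/3$, and
\begin{equation}
c=\sqrt K,\qquad q=\frac{2}{1+3K}\in(1,2),\qquad \sigma=q-1=\frac{1-3K}{1+3K}.
\end{equation}
Let $\eta=-dt^2+dx^2$. The spatially flat Friedmann solution of \eqref{EE} is
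\begin{equation}\label{FL}
\wt g_F=t^{2q}\eta,\qquad \rho_F=3q^2t^{-2-2q},\qquad \wt u_F=t^{-q}\p_t,\qquad t>0,\ x\in\R^3.
\end{equation}
In proper time $\tau$ its scale factor is a multiple of $\tau^{2/(3+3K)}$, so the expansion is decelerated. The linear perturbation theory of \eqref{FL} goes back to Lifshitz \cite{Lif}.

The nonlinear theory is well developed when the expansion is faster. With a positive cosmological constant and $0<K<1/3$, future stability was proved by Rodnianski and Speck \cite{RS} for irrotational fluids and by Speck \cite{Sp1} in general. See also L\"ubbe and Valiente Kroon \cite{LV} for radiation, Had\v zi\'c and Speck \cite{HS} for dust, and Oliynyk \cite{Ol} for a proof in a conformal wave gauge. Fajman, Ofner, Oliynyk and Wyatt \cite{FOOW} treated linear expansion.

Much less is known for decelerated expansion. On a fixed toroidal background with scale factor $\tau^\alpha$, Fajman, Maliborski, Ofner, Oliynyk and Wyatt \cite{FMOOW} proved that the homogeneous fluid is stable if $0<K<1-\frac{2}{3\alpha}$. The exponent of \eqref{FL} never meets this condition, and the computations of Marshall \cite{Mar} indicate that shocks form when \eqref{FL} is perturbed on $\mathbb T^3$. For $K=1/3$, Speck \cite{Sp2} proved shock formation on fixed non-accelerating backgrounds. When the Einstein equations are included, stability of decelerating solutions has been obtained for other kinds of matter. Taylor \cite{Tay} treated massless Vlasov matter on $\R^3$ in spherical symmetry, and Bernhardt \cite{Ber} treated a scalar field with exponential potential on $\mathbb T^3$ when $\alpha>2/3$. To our knowledge, the nonlinear future stability of \eqref{FL} as a solution of \eqref{EE} has been open for every $K\in(0,1/3)$.

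The aim of this paper is to prove this stability for localized perturbations, with no symmetry assumption. Our modified energy method resembles the one used by Liu, Zha and Zhou \cite{LZZ} for the large geodesic solutions of the Faddeev model. A large background puts linear terms that are not small into the equations for the perturbation. They build the dangerous part of these terms into a modified energy, whose positivity is checked by explicit computation. The rest need not be small: it only has to be integrable in time, or absorbed by the bounded ghost weight of Alinhac \cite{Ali}.

Around \eqref{FL} the linear terms have size $1/t$, and none of them is integrable. We therefore work at each spatial frequency $\xi$, with $s=t|\xi|$ as the time variable. For large $s$, an explicit correction of the energy decouples gravitational waves, sound waves and vorticity, since they travel at different speeds. For small $s$, the dynamics is governed by a constant matrix whose spectrum we compute. The remaining range of $s$, where the Jeans instability acts, is compact. There $dt/t=ds/s$ is integrable uniformly in $\xi$, and a ghost weight absorbs all linear terms, whatever their size.

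Several tools come from elsewhere. The division into zones is familiar for wave equations with damping $1/t$ (Wirth \cite{Wir}), and the correction resembles the compensating matrices of Shizuta and Kawashima \cite{SK}. Pointwise decay is obtained by the method of Klainerman and Sideris \cite{KS} and Sideris and Thomases \cite{ST}. Hou and Yin \cite{HY} showed that damping of size $1/t$ together with dispersion prevents shocks in small irrotational flows of the non-relativistic Euler equations without gravity.

We now fix notation and state the theorems. Section 2 reduces \eqref{EE} to a symmetric hyperbolic system and studies its linear part. Irrotational perturbations are treated in Section 3, and general ones in Section 4.

\subsection{Notations}

Greek indices run from $0$ to $3$ and Latin indices from $1$ to $3$, with $x^0=t$. Repeated indices are summed, and round brackets around indices denote symmetrization. We write $\nabla=(\p_1,\p_2,\p_3)$, $\p=(\p_t,\nabla)$, $r=|x|$ and $\langle x\rangle=(1+r^2)^{1/2}$. The norm of $L^2(\R^3)$ is $\|\cdot\|$, and the Fourier transform is unitary. We use the vector fields
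\[
Z=(\nabla,\Omega,S),\qquad \Omega_{ij}=x_i\p_j-x_j\p_i,\qquad S=t\p_t+x\cdot\nabla .
\]
A product of $|a|$ of them, in any order, is denoted by $Z^a$, and $|\phi|_j=\sum_{|a|\le j}|Z^a\phi|$.

Fix $1<\ell<3/2$ and set
\begin{equation}
\|\phi\|_{H^j_\ell}=\sum_{|a|\le j}\|\langle x\rangle^{\ell+|a|}\nabla^a\phi\|,\qquad
\|\phi\|_{(t)}=\|m(t|\xi|)\widehat\phi\,\|,\qquad m(s)=(1+s^{-1})^{\ell}.
\end{equation}
Constants $C$ depend only on $K$, $\ell$ and the exponent $\gamma$ in the theorems below.

\subsection{Main results}

Initial data on $\{t=1\}=\R^3$ consist of the induced metric $\bar g$, the second fundamental form $k$, the density $\bar\rho$, and the pull-back $\bar u$ of the one-form $\wt u_\mu dx^\mu$. They are assumed to be smooth and to satisfy the constraints
\begin{equation}\label{constr}
\begin{aligned}
R(\bar g)+(\tr_{\bar g}k)^2-|k|^2_{\bar g}&=2\bar\rho\big(1+(1+K)|\bar u|_{\bar g}^2\big),\\
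\dv_{\bar g}k-d\tr_{\bar g}k&=-(1+K)\bar\rho\,(1+|\bar u|^2_{\bar g})^{1/2}\,\bar u .
\end{aligned}
\end{equation}
The data of \eqref{FL} are $(e,qe,3q^2,0)$, where $e$ is the Euclidean metric. We consider data with
\begin{equation}\label{small}
\|\bar g-e\|_{H^5_\ell}+\|k-qe\|_{H^4_\ell}+\|\bar\rho-3q^2\|_{H^4_\ell}+\|\bar u\|_{H^4_\ell}\le\varepsilon .
\end{equation}
They are called irrotational if $d(\bar\rho^{K/(1+K)}\bar u)=0$. We write the solution as
\begin{equation}\label{ansatz}
\wt g=t^{2q}g,\qquad g=\eta+h,\qquad \wt u^\mu=t^{-q}u^\mu .
\end{equation}

\begin{thm}\label{thm1}
Let $0<K<1/3$ and $0<\gamma<\min\{\ell-1,\sigma\}$. There are $\varepsilon_0,C>0$ with the following property. For all irrotational data satisfying \eqref{constr} and \eqref{small} with $0<\varepsilon\le\varepsilon_0$, the system \eqref{EE} has a smooth solution on $[1,\infty)\times\R^3$ with these data. It is globally hyperbolic and future causally geodesically complete, and
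\begin{equation}\label{decay}
\sum_{|a|\le2}\Big|\nabla^a\Big(h,\ t\p h,\ \frac{\rho}{\rho_F}-1,\ u-\p_t\Big)\Big|\le C\varepsilon\,t^{-1-\gamma}.
\end{equation}
\end{thm}

Our second result allows vorticity. Note that $2\sigma>1$ exactly when $K<1/9$.

\begin{thm}\label{thm2}
Let $0<K<1/9$ and $0<\gamma<\min\{\ell-1,2\sigma-1\}$. There are $\varepsilon_0,C>0$ such that the conclusions of Theorem \ref{thm1} hold for all data satisfying \eqref{constr} and \eqref{small} with $0<\varepsilon\le\varepsilon_0$.
\end{thm}

\begin{rem}
There are many admissible data. The right side of \eqref{constr}, as a function of $(\bar\rho,\bar u)$, has invertible differential at $(3q^2,0)$. Hence every sufficiently small $C_c^\infty$ perturbation $(\bar g,k)$ of $(e,qe)$ is completed to admissible data by solving \eqref{constr} pointwise. If $k=q\bar g$, then $\bar u=0$ and the data are irrotational.
\end{rem}

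\begin{rem}
The range of $K$ in Theorem \ref{thm2} is optimal for the estimate \eqref{decay}; see Remark \ref{sharp}. We make no claim about global existence for rotational data when $K\ge1/9$.
\end{rem}

\section{Preliminaries}

\subsection{Reduction to a symmetric hyperbolic system}

From now on Greek indices are moved with $g$. Let $\Gamma^\alpha_{\mu\nu}$ be the Christoffel symbols of $g$, and let $\Gamma_\nu=g_{\nu\mu}g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$. We describe the fluid by the one-form
\[
w_\mu=fu_\mu,\qquad f=(\rho/\rho_F)^{K/(1+K)}.
\]
Since $f^2=-g^{\mu\nu}w_\mu w_\nu$, both $\rho/\rho_F$ and $u$ are smooth functions of $(g,w)$. The Friedmann solution is $g=\eta$, $w=-dt$.

\smallskip\noindent\emph{The fluid.}
The equation $\dv_{\wt g}\mathbf T=0$ is equivalent to the pair (see \cite{CB})
\[
\dv_{\wt g}\big(\rho^{1/(1+K)}\wt u\big)=0,\qquad \iota_{\wt u}\,d\big(\rho^{K/(1+K)}\wt g(\wt u,\cdot)\big)=0 .
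\]
We have $3q(1+K)=2q+2$ and $q(1-3K)=2\sigma$. So this pair reads
\begin{equation}\label{euler}
\dv_g(f^{1/K}u)=0,\qquad \iota_u\,d(t^{2\sigma}w)=0 .
\end{equation}
Put $G^{\mu\nu}=g^{\mu\nu}-(K^{-1}-1)u^\mu u^\nu$. Then \eqref{euler} says that the following quantities vanish:
\[
I_*=G^{\mu\nu}(\p_\mu w_\nu-\Gamma^\beta_{\mu\nu}w_\beta),\qquad
I_\nu=u^\mu(\p_\mu w_\nu-\p_\nu w_\mu)+\frac{2\sigma}{t}(u^0w_\nu-\delta^0_\nu u^\mu w_\mu).
\]
Identically $u^\nu I_\nu=0$ and $KG^{\alpha\nu}u_\nu=u^\alpha$. Hence \eqref{euler} is equivalent to $G^{\alpha\nu}I_\nu-u^\alpha I_*=0$, that is, to
\begin{equation}\label{fluid}
(u^\mu G^{\alpha\nu}-u^\alpha G^{\mu\nu}-u^\nu G^{\mu\alpha})\p_\mu w_\nu
=-u^\alpha G^{\mu\nu}\Gamma^\beta_{\mu\nu}w_\beta-\frac{2\sigma}{t}G^{\alpha\nu}(u^0w_\nu-\delta^0_\nu u^\mu w_\mu).
\end{equation}
The coefficients on the left are symmetric in $(\alpha,\nu)$. At the Friedmann solution the coefficient of $\p_tw$ is $\mathrm{diag}(K^{-1},1,1,1)$.

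\smallskip\noindent\emph{The metric.}
The conformal transformation law for the Ricci tensor gives
\begin{equation}\label{ricci}
\begin{aligned}
\Ric(\wt g)_{\mu\nu}={}&-\tfrac12g^{\alpha\beta}\p_\alpha\p_\beta h_{\mu\nu}+\p_{(\mu}\Gamma_{\nu)}+Q_{\mu\nu}
+\frac{2q(q+1)}{t^2}\delta^0_\mu\delta^0_\nu+\frac{2q}{t}\Gamma^0_{\mu\nu}\\
&-\Big(\frac{q(2q-1)}{t^2}g^{00}-\frac qtg^{0\alpha}\Gamma_\alpha\Big)g_{\mu\nu},
\end{aligned}
\end{equation}
where $Q_{\mu\nu}$ is a quadratic form in $\p h$ with coefficients smooth in $g$. We use the generalized wave gauge
\begin{equation}\label{gauge}
\Upsilon_\nu:=\Gamma_\nu-\frac{2q}{t}h_{0\nu}=0 .
\end{equation}
Replace $\Gamma_\nu$ by $2qh_{0\nu}/t$ in its two displayed occurrences in \eqref{ricci}. After multiplication by $2t^2$, the equation $\Ric(\wt g)=\mathbf T-\frac12(\tr_{\wt g}\mathbf T)\wt g$ becomes
\begin{equation}\label{red}
\begin{aligned}
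&-t^2g^{\alpha\beta}\p_\alpha\p_\beta h_{\mu\nu}+4qt\big(\p_{(\mu}h_{\nu)0}+\Gamma^0_{\mu\nu}\big)-4q\delta^0_{(\mu}h_{\nu)0}+2t^2Q_{\mu\nu}+4q(q+1)\delta^0_\mu\delta^0_\nu\\
&\quad-\big(2q(2q-1)g^{00}-4q^2g^{0\alpha}h_{0\alpha}\big)g_{\mu\nu}
=f^{\frac{1+K}{K}}\big(4q(q+1)u_\mu u_\nu+2q(2q-1)g_{\mu\nu}\big).
\end{aligned}
\end{equation}

\smallskip\noindent\emph{First order form.}
Define $U=(h,\Pi,\Phi,\psi,v)\in\R^{54}$ by
\[
\Pi=t\p_th+qh,\qquad \Phi_i=t\p_ih,\qquad w_0=-1-c\psi,\qquad w_i=v_i .
\]
The equations for $(h,\Pi,\Phi)$ are
\begin{equation}\label{first}
\begin{gathered}
\p_th=t^{-1}(\Pi-qh),\qquad g^{ij}(\p_t\Phi_j-\p_j\Pi)=-\sigma t^{-1}g^{ij}\Phi_j,\\
-g^{00}\p_t\Pi-2g^{0i}\p_i\Pi-g^{ij}\p_i\Phi_j=t^{-1}F(U),
\end{gathered}
\end{equation}
where the smooth function $F$ is read off from \eqref{red}. Multiply the row $\alpha=0$ of \eqref{fluid} by $-c$. Then \eqref{fluid} and \eqref{first} form a system
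\begin{equation}\label{sys}
A^0(U)\p_tU+A^i(U)\p_iU=t^{-1}\mathcal B(U).
\end{equation}
Its coefficients are smooth near $U=0$, the matrices $A^\mu$ are symmetric, $A^0(0)=I$ and $\mathcal B(0)=0$.

We use the standard local theory of symmetric hyperbolic systems \cite{Maj}. Small $C_c^\infty$ data give a unique smooth local solution, compactly supported at each time. It can be continued as long as $|U|$ stays small and $|\nabla U|$ stays bounded. Two small solutions whose data agree for $r\le R$ agree for $r\le R-2(t-1)$.

By \eqref{first}, $(t\p_t+\sigma)(\Phi-t\nabla h)=0$. Thus the relation $\Phi=t\nabla h$ propagates, and we only consider solutions that satisfy it. Next put
\[
\zeta=t^{2\sigma}\curl v,\qquad V^i=u^i/u^0 .
\]
Here $V$ is a smooth function of $U$ that vanishes at $0$. The second equation of \eqref{euler} gives $\p_t(t^{2\sigma}v)-\nabla(t^{2\sigma}w_0)=V\times\zeta$. Taking the curl, we obtain
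\begin{equation}\label{vort}
\p_t\zeta+V\cdot\nabla\zeta=\zeta\cdot\nabla V-\zeta\dv V .
\end{equation}

\begin{Lemma}\label{lemgauge}
Data satisfying \eqref{constr} and \eqref{small}, with $\varepsilon$ small, determine data for \eqref{sys} such that $\Phi=\nabla h$ and $\|U(1)\|_{H^4_\ell}\le C\varepsilon$. Every small smooth solution of \eqref{sys} with these data gives a solution of \eqref{EE} that induces $(\bar g,k,\bar\rho,\bar u)$.
\end{Lemma}

\begin{proof}
At $t=1$ set $h_{0\nu}=0$, $g_{ij}=\bar g_{ij}$, $\rho=\bar\rho$, $u_i=\bar u_i$, and
\[
\p_th_{ij}=2(k_{ij}-q\bar g_{ij}),\qquad \p_th_{00}=-\bar g^{ij}\p_th_{ij},\qquad
\p_th_{0l}=\bar g^{ij}\big(\p_i\bar g_{jl}-\tfrac12\p_l\bar g_{ij}\big).
\]
These values induce the given data, and $\Upsilon=0$ at $t=1$. The bound on $U(1)$ follows from the chain rule and the Sobolev inequality.

For a solution of \eqref{sys}, the equations \eqref{ricci} and \eqref{red} give
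\[
\Ric(\wt g)-\tfrac12R(\wt g)\wt g-\mathbf T=D-\tfrac12(\tr_gD)g,\qquad
D_{\mu\nu}=\p_{(\mu}\Upsilon_{\nu)}+\frac qtg^{0\alpha}\Upsilon_\alpha g_{\mu\nu}.
\]
At $t=1$ the $0\nu$ components of the left side vanish by \eqref{constr}, and those of the right side equal $\frac12\p_t\Upsilon_\nu$. By the Bianchi identity and \eqref{fluid}, the left side is divergence free for $\wt g$. This gives a linear homogeneous system for $\Upsilon$ with principal part $g^{\alpha\beta}\p_\alpha\p_\beta\Upsilon_\nu$ and zero Cauchy data. Hence $\Upsilon=0$.
\end{proof}

\subsection{The linear terms}

Let $A^i_0=A^i(0)$, $B=\mathcal B'(0)$ and $L=\p_t+A_0^i\p_i-t^{-1}B$. To first order in $U$ we have
\[
g^{00}=-1-h_{00},\qquad f=1+c\psi+\tfrac12h_{00},\qquad u_0=-1+\tfrac12h_{00},\qquad u_i=v_i,
\]
and $\p_{(\mu}h_{\nu)0}+\Gamma^0_{\mu\nu}=\frac12\p_th_{\mu\nu}$. The last cancellation is the reason for the choice \eqref{gauge}. Let $\varrho=\frac{1+K}{K}(c\psi+\frac12h_{00})$ be the linearized density contrast. The linearization of \eqref{red} is
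\begin{equation}\label{linwave}
t^2(\p_t^2-\Delta)h+2qt\p_th=\mathcal R,
\end{equation}
where
\begin{equation}\label{R}
\begin{gathered}
\mathcal R_{00}=-2q(2q+1)h_{00}+6q\varrho,\qquad \mathcal R_{0i}=2qh_{0i}-4q(q+1)v_i,\\
\mathcal R_{ij}=\big(2qh_{00}+2q(2q-1)\varrho\big)\delta_{ij}.
\end{gathered}
\end{equation}
Linearizing \eqref{fluid} as well, we find that $LU=0$ is the system
\begin{equation}\label{lin}
\left\{
\begin{aligned}
t\p_th&=\Pi-qh,\\
t(\p_t\Pi-\p_i\Phi_i)&=-\sigma\Pi+q\sigma h+\mathcal R,\\
t(\p_t\Phi_i-\p_i\Pi)&=-\sigma\Phi_i,\\
t(\p_t\psi+c\dv v)&=c(\Phi_i)_{0i}-\tfrac1{2c}(\Pi-qh)_{00}-\tfrac c2(\Pi-qh)_{ii},\\
t(\p_tv+c\nabla\psi)&=-2\sigma v .
\end{aligned}\right.
\end{equation}
The right side of \eqref{lin} is $BU$. For $\omega\in\mathbb S^2$ put $A(\omega)=\omega_iA^i_0$.

\begin{Lemma}\label{lemspec}
{\rm(i)} The eigenvalues of $A(\omega)$ are $0,\pm c,\pm1$, with constant multiplicities. Every eigenvector $Y$ of $A(\omega)$ satisfies $\mathrm{Re}\,(BY,Y)\le-\sigma|Y|^2$.

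{\rm(ii)} Every eigenvalue of $B$ has real part at most $1$.
\end{Lemma}

\begin{proof}
(i) The eigenvectors for $\pm1$ are $(0,\Pi,\mp\omega\otimes\Pi,0,0)$, and those for $\pm c$ are $(0,0,0,\psi,\pm\omega\psi)$. In both cases \eqref{lin} gives $(BY,Y)=-\sigma|Y|^2$. The kernel consists of the vectors $(h,0,\Phi,0,v)$ with $\omega_i\Phi_i=0$ and $\omega\cdot v=0$. On it,
\[
(BY,Y)=-q|h|^2-\sigma|\Phi|^2-2\sigma|v|^2 .
\]

(ii) The eigenvalues of $B$ are the exponents $\lambda$ of the solutions $t^\lambda Y$ of \eqref{lin} with constant $Y\ne0$. If $\Phi\neq0$ or $v\ne0$, then $\lambda\in\{-\sigma,-2\sigma\}$. So let $\Phi=0$, $v=0$ and $\lambda\ne0$. By \eqref{linwave} and the equation for $\psi$,
\[
zh=\mathcal R,\qquad z=\lambda(\lambda+2q-1),\qquad \varrho=-\frac{q+1}{q}\varphi,\qquad\varphi=\tfrac13h_{ii}.
\]
In particular $h\neq0$. If some $h_{0i}\ne0$, then $z=2q$ and $\lambda\in\{1,-2q\}$. If the trace-free part of $(h_{ij})$ is nonzero, then $z=0$ and $\lambda=1-2q$. Otherwise $(h_{00},\varphi)\ne0$ solves
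\[
zh_{00}=-2q(2q+1)h_{00}-6(q+1)\varphi,\qquad z\varphi=2qh_{00}-2(2q-1)(q+1)\varphi .
\]
The determinant of this system is
\begin{multline*}
\big(z+2q(2q+1)\big)\big(z+2(2q-1)(q+1)\big)+12q(q+1)\\
=\big(\lambda^2+(2q+1)\lambda+4q(q+1)\big)\big(\lambda^2+(2q-3)\lambda+4q^2+2\big).
\end{multline*}
Both factors have discriminant $1-12q-12q^2<0$. Hence $\mathrm{Re}\,\lambda$ equals $-\frac12-q$ or $\frac32-q$, and both are less than $1$.
\end{proof}

With $s=t|\xi|$ and $\omega=\xi/|\xi|$, the equation $LW=0$ becomes $s\p_s\widehat W=(B-isA(\omega))\widehat W$. For a Hermitian matrix $M(s,\omega)$ we then have $s\p_s(M\widehat W,\widehat W)=((\mathcal DM)\widehat W,\widehat W)$, where
\[
\mathcal DM=s\p_sM+MB+B^*M+is[A(\omega),M].
\]
The next lemma provides the modified energy.

\begin{Lemma}\label{lemM}
Let $0<\gamma<\min\{\ell-1,\sigma\}$. There is a smooth Hermitian matrix function $M$ on $(0,\infty)\times\mathbb S^2$ such that
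\begin{gather}
\mathcal DM\le-2\gamma M,\label{M1}\\
C^{-1}m(s)^2I\le M\le Cm(s)^2I,\qquad |s\p_sM|+(1+s)|M-I|\le Cm(s)^2 .\label{M2}
\end{gather}
\end{Lemma}

\begin{proof}
Let $\lambda_j$ be the five distinct eigenvalues of $A(\omega)$, and let $P_j(\omega)$ be the orthogonal eigenprojections. Define the Hermitian matrices
\[
N(\omega)=\sum_{j\ne l}\frac{i\,P_j(B+B^*)P_l}{\lambda_j-\lambda_l},\qquad M_\infty=I+s^{-1}N .
\]
Then $i[A,N]=-\sum_{j\ne l}P_j(B+B^*)P_l$. By Lemma \ref{lemspec}(i),
\[
\mathcal DM_\infty=\sum_jP_j(B+B^*)P_j+O(s^{-1})\le(-2\sigma+Cs^{-1})I .
\]
Since $\gamma<\sigma$, there is $s_1>1$ such that $M_\infty\ge\frac12I$ and $\mathcal DM_\infty\le-2\gamma M_\infty$ for $s\ge s_1$.

By Lemma \ref{lemspec}(ii), all eigenvalues of $B_1=B-(\ell-\gamma)I$ have negative real part. So $H=\int_0^\infty e^{yB_1^*}e^{yB_1}dy$ is positive definite and $HB_1+B_1^*H=-I$. For $M_0=s^{-2\ell}H$ we get
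\[
\mathcal DM_0+2\gamma M_0=s^{-2\ell}\big(-I+is[A,H]\big).
\]
This is negative definite for $s\le s_0$, if $s_0\in(0,1)$ is small.

Let $\wt M$ be a smooth convex combination of $M_0$ and $M_\infty$, equal to $M_0$ for $s\le s_1$ and to $M_\infty$ for $s\ge2s_1$. It is positive definite. By compactness, $\mathcal D\wt M+2\gamma\wt M\le C_*\wt M$ on $[s_0,2s_1]\times\mathbb S^2$ for some $C_*$. Choose $0\le\kappa\in C_c^\infty(0,\infty)$ with $\kappa\ge C_*$ on $[s_0,2s_1]$, and insert the ghost weight:
\[
M=e^{\Lambda(s)}\wt M,\qquad \Lambda(s)=\int_s^\infty\kappa(y)\frac{dy}{y}.
\]
Then $\mathcal DM=e^\Lambda(\mathcal D\wt M-\kappa\wt M)$, which proves \eqref{M1}. The function $\Lambda$ is constant for small $s$ and zero for large $s$, so \eqref{M2} follows from the formulas for $M_0$ and $M_\infty$.
\end{proof}

\subsection{Commutation relations}

The system \eqref{lin} is invariant under rotations that act on $x$ and on all spatial indices of $U$. The generators are $\wt\Omega_{ij}=\Omega_{ij}+J_{ij}$, with constant matrices $J_{ij}$. Put $\wt Z=(\nabla,\wt\Omega,S)$. Then
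\begin{equation}\label{comm}
[L,\nabla]=0,\qquad[L,\wt\Omega]=0,\qquad LS=(S+1)L .
\end{equation}
Each $\wt Z^a$ equals $Z^a$ plus shorter products with constant matrix coefficients, and conversely. In particular $\sum_{|a|\le j}|\wt Z^aU|$ is comparable to $|U|_j$.

Let $W_h,W_\Phi,W_v$ denote the corresponding components of $W=\wt Z^aU$. The gradient and the curl are rotation covariant, and $[S,t\nabla]=0$. Therefore
\begin{equation}\label{struct}
W_\Phi=t\nabla W_h,\qquad |\curl W_v|\le Ct^{-2\sigma}|\zeta|_{|a|}.
\end{equation}
Set $b^i(U)=A^i_0-A^0(U)^{-1}A^i(U)$, so that $b^i(0)=0$.

\begin{Lemma}\label{lemcomm}
Let $U$ solve \eqref{sys} for $t\geq 1$, with $|U|_2$ small. For $|a|\le4$, the function $W=\wt Z^aU$ satisfies
\begin{equation}\label{Weq}
LW=b^i(U)\p_iW+R_a,\qquad |R_a|\le C|U|_2|U|_4 .
\end{equation}
\end{Lemma}

\begin{proof}
Multiplying \eqref{sys} by $A^0(U)^{-1}$ gives $LU=b^i(U)\p_iU+t^{-1}n(U)$, where $n$ is smooth and vanishes to second order at $0$. Apply \eqref{comm}, the relation $St^{-1}=-t^{-1}$ and the chain rule. Apart from $b^i\p_iW$, every term is a bounded coefficient times a product of at least two factors $Z^{a_j}U$, with $|a_j|\le4$ and $\sum_j|a_j|\le5$. At most one factor has order greater than $2$.
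\end{proof}

\subsection{Sobolev and Hardy type inequalities}

\begin{Lemma}
For $\phi\in C_c^\infty(\R^3)$ and $t\ge1$,
\begin{gather}
\|\phi\|_{L^6}\le C\|\nabla\phi\|,\qquad\|\phi\|_{L^\infty}\le C\|\nabla\phi\|+C\|\nabla^2\phi\|,\label{sob1}\\
r|\phi(x)|\le C\sum_{|a|\le1}\|\nabla\Omega^a\phi\|+C\sum_{|a|\le2}\|\Omega^a\phi\|,\label{sob2}\\
\|\phi\|_{(1)}\le C\|\langle x\rangle^\ell\phi\|,\label{hardy}\\
\|\phi\|\le\|\phi\|_{(t)}\le C\|\phi\|+Ct^{-3/2}\|\phi\|_{L^1}.\label{low}
\end{gather}
\end{Lemma}

\begin{proof}
The inequalities \eqref{sob1} are standard, and \eqref{sob2} can be found in \cite{Sid}. The estimate \eqref{hardy} follows from Hardy's inequality $\||\xi|^{-\ell}\widehat\phi\|\le C\|\widehat\phi\|_{\dot H^\ell}$, valid for $0\le\ell<3/2$. For \eqref{low}, use $m\le C$ where $t|\xi|\ge1$. On the complement use $|\widehat\phi|\le C\|\phi\|_{L^1}$ and $\int_{t|\xi|\le1}(t|\xi|)^{-2\ell}d\xi=Ct^{-3}$.
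\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $U$ be a smooth solution of \eqref{sys} on $[1,T]$, compactly supported in $x$, with $\Phi=t\nabla h$. Fix a smooth function $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Put $\chi=\chi_0(r/(ct))$ and define
\begin{gather*}
E(t)=\sum_{|a|\le4}\|\wt Z^aU(t)\|_{(t)}^2,\qquad \mathcal V(t)=\sum_{|a|\le3}\|Z^a\zeta(t)\|^2,\\
\X(t)=\big\||U|_2(t)\big\|_{L^\infty}+\sum_{|a|\le3}\|\nabla(\chi\wt Z^aU)(t)\| .
\end{gather*}
In the next two subsections we assume only that $E\le\varepsilon_1$ on $[1,T]$, for a small constant $\varepsilon_1=\varepsilon_1(K,\ell,\gamma)$. Then $|U|_2$ is small by \eqref{sob1}. Irrotationality is not used there, so the estimates will also serve in Section 4.

\subsection{Energy estimates}

For $W=\wt Z^aU$ with $|a|\le4$, set
\[
e_a=\int(A^0(U)W,W)\,dx+\int\big((M-I)\widehat W,\widehat W\big)\,d\xi,\qquad \wt E=\sum_{|a|\le4}e_a,
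\]
where $M=M(t|\xi|,\xi/|\xi|)$ is given by Lemma \ref{lemM}. By Plancherel's theorem,
\begin{equation}\label{equiv}
\Big|e_a-\int(M\widehat W,\widehat W)\,d\xi\Big|\le C\|U\|_{L^\infty}\|W\|^2 .
\end{equation}
Together with \eqref{M2}, this gives $C^{-1}E\le\wt E\le CE$.

\begin{Lemma}
We have
\begin{equation}\label{energy}
\frac{d}{dt}\wt E+\frac{2\gamma}{t}\wt E\le C\big(\X+t^{-3/2}E^{1/2}\big)\wt E .
\end{equation}
\end{Lemma}

\begin{proof}
Multiplying \eqref{Weq} by $A^0(U)$ gives $A^\mu(U)\p_\mu W=A^0(U)(t^{-1}BW+R_a)$. By \eqref{sys}, $|\p U|\le C|U|_1$. Since the $A^\mu$ are symmetric, integration by parts yields
\begin{equation}\label{en1}
\frac{d}{dt}\int(A^0(U)W,W)\,dx=\frac1t\int\big((B+B^*)\widehat W,\widehat W\big)d\xi+O(\X E).
\end{equation}
We may differentiate the second part of $e_a$ under the integral sign, by \eqref{M2}, the compact support of $W$ and $2\ell<3$. This gives
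\begin{equation}\label{en2}
\frac{d}{dt}\int\big((M-I)\widehat W,\widehat W\big)d\xi
=\frac1t\int\big((\mathcal DM-B-B^*)\widehat W,\widehat W\big)d\xi+2\,\mathrm{Re}\int\big((M-I)\widehat W,\widehat{LW}\big)d\xi .
\end{equation}

Write $LW=\p_i\phi^i+\phi^0$, where $\phi^i=b^i(U)W$ and $\phi^0=R_a-\p_i(b^i(U))W$. Each $\phi^\mu$ is bounded pointwise by $C|U|_2|U|_4$. Hence $\|\phi^\mu\|\le C\X E^{1/2}$ and $\|\phi^\mu\|_{L^1}\le CE$. Since $|\xi|\le s$, \eqref{M2} gives $(1+|\xi|)|M-I|\le Cm^2$, so no derivative is lost. By \eqref{low}, the last term of \eqref{en2} is at most
\[
C\|W\|_{(t)}\sum_\mu\|\phi^\mu\|_{(t)}\le C\big(\X+t^{-3/2}E^{1/2}\big)E .
\]
Now add \eqref{en1} and \eqref{en2}, use \eqref{M1} and \eqref{equiv}, and sum over $a$.
\end{proof}

\subsection{$L^\infty$ estimates}

\begin{Lemma}
We have
\begin{equation}\label{Xest}
\X\le Ct^{-1}E^{1/2}+Ct^{-2\sigma}\mathcal V^{1/2}.
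\end{equation}
\end{Lemma}

\begin{proof}
Let $W=\wt Z^aU$ with $|a|\le3$, and let $Y=\chi W$. From $t\p_t=S-x\cdot\nabla$ we obtain
\[
tA^i_0\p_iW-x\cdot\nabla W=tLW+BW-SW .
\]
By \eqref{Weq}, $\|LW\|\le C\X E^{1/2}$. Moreover $|\nabla\chi|\le C/t$, and $r\le ct/2$ on the support of $\chi$. Therefore
\begin{equation}\label{ks1}
\|A^i_0\p_iY\|\le\frac c2\|\nabla Y\|+C(t^{-1}+\X)E^{1/2}.
\end{equation}
On the other hand,
\[
A^i_0\p_iY=(0,\ -\dv Y_\Phi,\ -\nabla Y_\Pi,\ c\dv Y_v,\ c\nabla Y_\psi).
\]
We have $c<1$, and $\|\nabla\phi\|^2=\|\dv\phi\|^2+\|\curl\phi\|^2$ for vector fields $\phi$. Using also \eqref{struct}, we get
\begin{align*}
c\|\nabla Y\|&\le\|A_0^i\p_iY\|+\|\nabla Y_h\|+\|\curl Y_\Phi\|+\|\curl Y_v\|\\
&\le\|A_0^i\p_iY\|+Ct^{-1}E^{1/2}+Ct^{-2\sigma}\mathcal V^{1/2}.
\end{align*}
Combining this with \eqref{ks1} gives
\begin{equation}\label{ks2}
\sum_{|a|\le3}\|\nabla(\chi\wt Z^aU)\|\le C(t^{-1}+\X)E^{1/2}+Ct^{-2\sigma}\mathcal V^{1/2}.
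\end{equation}

Now let $|a|\le2$. Then $\|\nabla\p_j(\chi W)\|\le\|\nabla(\chi\p_jW)\|+Ct^{-1}E^{1/2}$. By \eqref{sob1}, $\|\chi W\|_{L^\infty}$ is also bounded by a constant times the right side of \eqref{ks2}. This controls $W$ for $r\le ct/4$. For $r\ge ct/4$, \eqref{sob2} gives $|W|\le Ct^{-1}E^{1/2}$. Thus
\[
\X\le C(t^{-1}+\X)E^{1/2}+Ct^{-2\sigma}\mathcal V^{1/2}.
\]
The term $C\X E^{1/2}$ is absorbed on the left if $\varepsilon_1$ is small.
\end{proof}

\subsection{Conclusion of the proof}\label{concl}

\noindent\emph{Step 1. Compactly supported data.}
Let $U(1)\in C_c^\infty$ satisfy $\Phi=\nabla h$ and $\|U(1)\|_{H^4_\ell}\le C\varepsilon$. The constraints \eqref{constr} are not needed in this step.

At $t=1$, each $Z^aU$ with $|a|\le4$ is a linear combination of terms $x^{a''}\nabla^{a'}\p_t^jU$ with $|a''|\le|a'|$ and $|a'|+j\le4$. Eliminate the time derivatives by \eqref{sys}. Each term is then bounded by a sum of nonempty products of factors $\langle x\rangle^{|a_i|}|\nabla^{a_i}U|$ with $\sum|a_i|\le4$. The factors with $|a_i|\le2$ are $O(\varepsilon)$ in $L^\infty$ by the Sobolev inequality. Hence $\|\langle x\rangle^\ell|U|_4(1)\|\le C\varepsilon$, and \eqref{hardy} gives
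\begin{equation}\label{init}
E(1)+\mathcal V(1)\le C\varepsilon^2 .
\end{equation}

Suppose in addition that $\curl v=0$ at $t=1$. Then $\zeta\equiv0$ by \eqref{vort}. Assume that
\begin{equation}\label{boot}
E(t)^{1/2}\le2A_1\varepsilon t^{-\gamma}\qquad\text{on }[1,T],
\end{equation}
where $A_1$ will be fixed below and $A_1\varepsilon$ is small. By \eqref{Xest}, $\X\le CA_1\varepsilon t^{-1-\gamma}$. So \eqref{energy} gives
\[
\frac{d}{dt}(t^{2\gamma}\wt E)\le CA_1\varepsilon\,t^{-1-\gamma}\,(t^{2\gamma}\wt E).
\]
By Gronwall's inequality and \eqref{init},
\begin{equation}\label{improve}
E(t)^{1/2}\le C_0e^{CA_1\varepsilon}\varepsilon t^{-\gamma},
\end{equation}
where $C_0$ is independent of $A_1$ and $T$, and $E(1)^{1/2}\le C_0\varepsilon$. Take $A_1=2C_0$ and then $\varepsilon_0$ small. Then \eqref{improve} improves \eqref{boot} by a factor $2$. By continuity and the continuation criterion, the solution is global and
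\begin{equation}\label{Udecay}
|U|_2\le C\varepsilon t^{-1-\gamma}.
\end{equation}

\smallskip\noindent\emph{Step 2. General data.}
Let $U(1)$ be given by Lemma \ref{lemgauge}. For $R\ge1$ let $\chi_R=\chi_0(r/(4R))$. Replace $(h,\Pi,\Phi,\psi)$ by $(\chi_Rh,\chi_R\Pi,\nabla(\chi_Rh),\chi_R\psi)$. The data are irrotational, so $v=\nabla\phi$ for a function $\phi$. Replace $v$ by $\nabla(\chi_R(\phi-\phi_R))$, where $\phi_R$ is the mean of $\phi$ on $\{R\le r\le2R\}$.

By Poincar\'e's inequality on this annulus, the new data have $H^4_\ell$ norm at most $C\varepsilon$, uniformly in $R$. They agree with $U(1)$ for $r\le R$. Step 1 gives global solutions $U_R$ satisfying \eqref{Udecay}, and $U_R=U_{R'}$ for $r\le R-2(t-1)$ whenever $R'\ge R$. They therefore define a global smooth solution with data $U(1)$ that satisfies \eqref{Udecay}.

By Lemma \ref{lemgauge}, this solution solves \eqref{EE}. The quantities $h$, $t\p h$, $\rho/\rho_F-1$ and $u-\p_t$ are smooth functions of $U$ that vanish at $0$. Hence \eqref{decay} holds.

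\smallskip\noindent\emph{Step 3. Completeness.}
Since $h$ is small, $|dx/dt|\le2$ along causal curves. So every slice $\{t=\mathrm{const}\}$ is a Cauchy hypersurface. Consider a future-directed causal geodesic with affine tangent $\dot x$ and $\wt g(\dot x,\dot x)=-\nu_0$, where $\nu_0\in\{0,1\}$. Let $p_i=\wt g_{i\mu}\dot x^\mu$ and $|p|^2=p_ip_i$. The normalization reads
\[
|g^{00}|^{-1}(t^{2q}\dot t)^2=\hat g^{ij}p_ip_j+\nu_0t^{2q},
\]
where $(\hat g^{ij})$ is the inverse of $(g_{ij})$. Thus $t^{2q}\dot t\le C(|p|+t^q)$.

The geodesic equation gives $\dot p_i=\frac12t^{2q}\p_ih_{\alpha\beta}\dot x^\alpha\dot x^\beta$. Since $|\nabla h|\le Ct^{-2}$, we get
\[
\Big|\frac{dp}{dt}\Big|\le Ct^{-2}(|p|+t^q).
\]
By Gronwall's inequality, $t^{-q}|p|$ is bounded along the geodesic. Hence $\dot t$ and all $\dot x^i$ are bounded, and the geodesic exists for all future values of its affine parameter. Theorem \ref{thm1} is proved.\qed

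\section{Proof of Theorem \ref{thm2}}

Vorticity is carried by the flow and does not disperse, so its decay must come from the expansion alone. We shall show that $\mathcal V$ stays bounded. Since $2\sigma-1<\sigma$, the present $\gamma$ is admissible in Lemma \ref{lemM}. Thus \eqref{energy}, \eqref{Xest} and \eqref{init} remain valid.

\subsection{Vorticity estimates}

\begin{Lemma}
Under the assumptions made at the beginning of Section 3,
\begin{equation}\label{Vest}
\frac{d}{dt}\mathcal V\le C\big(\X+t^{-1}E^{1/2}\big)\mathcal V .
\end{equation}
\end{Lemma}

\begin{proof}
Let $|a|\le3$. By \eqref{vort}, the function $F_a=(\p_t+V\cdot\nabla)Z^a\zeta$ is a linear combination of components of
\[
Z^{a'}V\otimes\nabla Z^{a''}\zeta\quad(|a''|\le2)\qquad\text{and}\qquad\nabla Z^{a'}V\otimes Z^{a''}\zeta,
\]
with $|a'|+|a''|\le3$. Since $V$ is a smooth function of $U$ that vanishes at $0$, the chain rule gives
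\[
|F_a|\le C|U|_2|\zeta|_3+C\Big(|U|_3+\sum_{|a'|\le3}|\nabla\wt Z^{a'}U|\Big)|\zeta|_1 .
\]
The first term has $L^2$ norm at most $C\X\mathcal V^{1/2}$. We estimate the second in two regions.

For $r\ge ct/4$, \eqref{sob2} gives $|\zeta|_1\le Ct^{-1}\mathcal V^{1/2}$. The $L^2$ norm of the second term on this region is therefore at most $Ct^{-1}E^{1/2}\mathcal V^{1/2}$.

For $r\le ct/4$ we have $\chi=1$. By H\"older's inequality and \eqref{sob1}, the $L^2$ norm on this region is at most
\[
C\sum_{|a'|\le3}\Big(\|\chi\wt Z^{a'}U\|_{L^6}\big\||\zeta|_1\big\|_{L^3}+\|\nabla(\chi\wt Z^{a'}U)\|\,\big\||\zeta|_1\big\|_{L^\infty}\Big)\le C\X\mathcal V^{1/2}.
\]
Finally, $\frac{d}{dt}\|Z^a\zeta\|^2\le\|\dv V\|_{L^\infty}\|Z^a\zeta\|^2+2\|F_a\|\|Z^a\zeta\|$. Summing over $a$ gives \eqref{Vest}.
\end{proof}

\subsection{Conclusion of the proof}

First let $U(1)\in C_c^\infty$, with $\Phi=\nabla h$ and $\|U(1)\|_{H^4_\ell}\le C\varepsilon$. Assume that
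\begin{equation}\label{boot2}
t^\gamma E(t)^{1/2}+\mathcal V(t)^{1/2}\le2A_2\varepsilon\qquad\text{on }[1,T],
\end{equation}
with $A_2\varepsilon$ small. Since $2\sigma>1+\gamma$, \eqref{Xest} gives $\X\le CA_2\varepsilon t^{-1-\gamma}$. Hence the coefficients on the right sides of \eqref{energy} and \eqref{Vest} have integrals at most $CA_2\varepsilon$ over $[1,T]$. By Gronwall's inequality and \eqref{init},
\[
t^\gamma E(t)^{1/2}+\mathcal V(t)^{1/2}\le C_1e^{CA_2\varepsilon}\varepsilon ,
\]
where $C_1$ is independent of $A_2$ and $T$. Take $A_2=2C_1$ and then $\varepsilon_0$ small. This improves \eqref{boot2} by a factor $2$. So the solution is global and satisfies \eqref{Udecay}.

For general data we repeat Step 2 of Section \ref{concl}, now replacing $v$ by $\chi_Rv$. Step 3 is unchanged. Theorem \ref{thm2} is proved.\qed

\begin{rem}\label{sharp}
Let $1/9\le K<1/3$. Then no solution with nonzero vorticity satisfies \eqref{decay} with $\varepsilon$ small, for any $\gamma>0$. Indeed, \eqref{vort} does not depend on the gauge \eqref{gauge}, and \eqref{decay} makes $\|\nabla V\|_{L^\infty}$ integrable in time. So $|\zeta|$ is bounded below along any flow line on which it is initially nonzero. It follows that $\|\curl v(t)\|_{L^\infty}\ge c_0t^{-2\sigma}\ge c_0t^{-1}$ for some $c_0>0$, which contradicts \eqref{decay}.
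\end{rem}

\begin{thebibliography}{99}\small
\bibitem{Ali} S. Alinhac, The null condition for quasilinear wave equations in two space dimensions I, Invent. Math. 145 (2001), 597--618.
\bibitem{Ber} L. Bernhardt, Future stability of solutions of the Einstein-nonlinear scalar field system with decelerated expansion, arXiv preprint, 2025.
\bibitem{CB} Y. Choquet-Bruhat, General Relativity and the Einstein Equations, Oxford University Press, 2009.
\bibitem{FMOOW} D. Fajman, M. Maliborski, M. Ofner, T. Oliynyk and Z. Wyatt, Stability of fluids in spacetimes with decelerated expansion, arXiv preprint, 2025.
\bibitem{FOOW} D. Fajman, M. Ofner, T. Oliynyk and Z. Wyatt, The stability of relativistic fluids in linearly expanding cosmologies, Int. Math. Res. Not. (2024).
\bibitem{HS} M. Had\v zi\'c and J. Speck, The global future stability of the FLRW solutions to the dust-Einstein system with a positive cosmological constant, J. Hyperbolic Differ. Equ. 12 (2015), 87--188.
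\bibitem{HY} F. Hou and H. Yin, On the global existence and blowup of smooth solutions to the multi-dimensional compressible Euler equations with time-depending damping, Nonlinearity 30 (2017), 2485--2517.
\bibitem{KS} S. Klainerman and T. Sideris, On almost global existence for nonrelativistic wave equations in 3D, Comm. Pure Appl. Math. 49 (1996), 307--321.
\bibitem{Lif} E. Lifshitz, On the gravitational stability of the expanding universe, J. Phys. (USSR) 10 (1946), 116--129.
\bibitem{LZZ} J. Liu, D. Zha and Y. Zhou, Global nonlinear stability of geodesic solutions of evolutionary Faddeev model, arXiv preprint, 2019.
\bibitem{LV} C. L\"ubbe and J. A. Valiente Kroon, A conformal approach for the analysis of the non-linear stability of radiation cosmologies, Ann. Physics 328 (2013), 1--25.
\bibitem{Maj} A. Majda, Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables, Springer, 1984.
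\bibitem{Mar} E. Marshall, Instability of slowly expanding FLRW spacetimes, arXiv preprint, 2025.
\bibitem{Ol} T. Oliynyk, Future stability of the FLRW fluid solutions in the presence of a positive cosmological constant, Comm. Math. Phys. 346 (2016), 293--312.
\bibitem{RS} I. Rodnianski and J. Speck, The nonlinear future stability of the FLRW family of solutions to the irrotational Euler--Einstein system with a positive cosmological constant, J. Eur. Math. Soc. 15 (2013), 2369--2462.
\bibitem{SK} Y. Shizuta and S. Kawashima, Systems of equations of hyperbolic-parabolic type with applications to the discrete Boltzmann equation, Hokkaido Math. J. 14 (1985), 249--275.
\bibitem{Sid} T. Sideris, Nonresonance and global existence of prestressed nonlinear elastic waves, Ann. of Math. 151 (2000), 849--874.
\bibitem{ST} T. Sideris and B. Thomases, Local energy decay for solutions of multi-dimensional isotropic symmetric hyperbolic systems, J. Hyperbolic Differ. Equ. 3 (2006), 673--690.
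\bibitem{Sp1} J. Speck, The nonlinear future stability of the FLRW family of solutions to the Euler--Einstein system with a positive cosmological constant, Selecta Math. 18 (2012), 633--715.
\bibitem{Sp2} J. Speck, The stabilizing effect of spacetime expansion on relativistic fluids with sharp results for the radiation equation of state, Arch. Ration. Mech. Anal. 210 (2013), 535--579.
\bibitem{Tay} M. Taylor, Future stability of expanding spatially homogeneous FLRW solutions of the spherically symmetric Einstein--massless Vlasov system with spatial topology $\R^3$, J. Math. Phys. 65 (2024).
\bibitem{Wir} J. Wirth, Solution representations for a wave equation with weak dissipation, Math. Methods Appl. Sci. 27 (2004), 101--124.
\end{thebibliography}

\end{document}
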